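\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate]{label=(\alph*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\relint}{relint}
\DeclareMathOperator{\st}{st}

\begin{document}

\title{Dissection of Simplices into Boundedly Many Orthoschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $d$-simplex, however degenerate, can be dissected into a number of orthoschemes that is bounded in terms of $d$ alone. This is the uniform version of Hadwiger's conjecture from 1956; such bounds were known for $d\le 5$. It follows that a convex $d$-polytope with $n$ vertices can be dissected into $O(n^{\lfloor d/2\rfloor})$ orthoschemes, which is the optimal order, and that a uniform bound holds for spherical simplices as well.
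\end{abstract}
\maketitle

\section{Introduction}

Orthoschemes, also called path-simplices, are the higher dimensional analogues of right triangles. Since Schl\"afli they have served as building blocks for volume computations and for the theory of scissors congruence. They have no obtuse dihedral angles, which also makes them important in numerical analysis~\cite{BKKS09}. The Kuhn simplices underlying the bisection routine of Maubach~\cite{Mau95} and Traxler~\cite{Tra97} are examples.

An altitude splits any triangle into two right triangles. Hadwiger~\cite{Had56} conjectured that simplices of every dimension can be dissected into orthoschemes. Lenhard~\cite{Len60} showed that $12$ pieces suffice for $d=3$. After work of Charsischwili and Kaiser, Tschirpke obtained the bound $500$ for $d=4$~\cite{Tsc93} and settled the case $d=5$~\cite{Tsc94}; see~\cite{BKKS09} for the history. We know of no published solution for any $d\ge 6$. Signed decompositions, in which orthoschemes may be subtracted, exist in all dimensions~\cite{Had57} and were recently used on the sphere~\cite{Lot26}, but they do not give dissections.

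The conjecture has two versions. The weak one asks for finitely many pieces. The uniform one asks, as in the results just quoted, for a number of pieces that depends only on $d$. The second does not follow from the first by compactness, since a sequence of simplices can degenerate on many scales at once. This paper proves the uniform version.

\begin{definition}
All polytopes in this paper are convex.
\begin{enumerate}
\item A $k$-simplex is an \emph{orthoscheme} if its vertices can be ordered as $v_0,\dots,v_k$ such that the vectors $v_1-v_0,\dots,v_k-v_{k-1}$ are pairwise orthogonal.
\item A \emph{dissection} of a $k$-polytope $P$ is a finite family of $k$-polytopes with disjoint relative interiors and union $P$.
\end{enumerate}
\end{definition}

\begin{theorem}[Main result]\label{thm:main}
For every $d\in\N$ there is a number $N(d)$ such that every $d$-simplex in $\R^d$ has a dissection into at most $N(d)$ orthoschemes.
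\end{theorem}

The parts of the proof are assembled in Section~\ref{sec:summary}. There we also derive the following consequences. A spherical simplex is called an orthoscheme if its facets can be ordered such that any two non-consecutive facets are perpendicular.

\begin{theorem}[Polytopes and spherical simplices]\label{thm:cons}
Let $d\ge2$.
\begin{enumerate}
\item Every $d$-polytope with $n$ vertices has a dissection into at most $C(d)\,n^{\lfloor d/2\rfloor}$ orthoschemes. The exponent is optimal.
\item Every spherical $d$-simplex has a dissection into at most $N(d+1)$ spherical orthoschemes.
\end{enumerate}
\end{theorem}

The known proofs for $d\le5$ track the effect of single cuts on the dihedral angles through many cases. Our argument instead resembles the scheme by which Diening, Storn, and Tscherpel~\cite{DST23} carried the grading estimate for bisection from the plane to all dimensions. They compare all simplices with one regularized size function and cover neighborhoods by layers. Whenever their argument has to restart at a critical vertex, the dimension of a macro face increases, so that the number of restarts is independent of the mesh. We need none of their estimates, but similar bookkeeping makes our construction terminate. The ingredients are as follows.
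\begin{itemize}
\item A degenerating sequence of simplices is treated as one simplex with infinitesimal features (Section~\ref{sec:prelim}). We cut it into \emph{boxes} with affine widths. The smallest width takes the role of the mesh size function (Section~\ref{sec:cells}).
\item We subdivide each box until one direction is the thinnest everywhere, without creating widths below the size function. Each restart of this argument uses up one direction (Section~\ref{sec:order}).
\item From a thin piece we remove \emph{layers} as thick as the size function. The remaining core reduces to a lower dimensional problem. In each layer the dimension of the cross-section has increased (Section~\ref{sec:tubes}).
\item At the end only simplices of non-degenerate shape remain. We treat them by \emph{bisection of two opposite subsimplices} and the same layers (Section~\ref{sec:real}).
\end{itemize}
As in Hadwiger's problem, the dissections need not be face-to-face. The proof does not give an explicit value of $N(d)$.

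\section{Centers, bisection, and scales}\label{sec:prelim}

Section~\ref{sec:centers} recalls a criterion for dissectability and Section~\ref{sec:bisec} a property of bisection. Section~\ref{sec:scales} introduces the field over which we work. Whenever we cut a polytope, pieces of lower dimension are discarded.

\subsection{Centers}\label{sec:centers}
Faces are non-empty and include the polytope itself. We write $c_F$ for the orthogonal projection of a point $c$ onto $\aff F$.

\begin{definition}[Center]
A point $c\in P$ is a \emph{center} of the polytope $P$ if $c_F\in\relint F$ for all faces $F$ of $P$.
\end{definition}

The next lemma is classical, compare~\cite{BCER95,BKKS09}.

\begin{lemma}[Centers and orthoschemes]\label{lem:center}\
\begin{enumerate}
\item A polytope with a center has a dissection into orthoschemes.
\item Every relative interior point of an orthogonal product of orthoschemes is a center.
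\end{enumerate}
\end{lemma}

\begin{proof}
The simplices $[c_{F_0},\dots,c_{F_k}]$, where $F_0\subset\dots\subset F_k=P$ runs through the complete flags, form a barycentric subdivision of $P$. The vector $c_{F_{j+1}}-c_{F_j}$ is orthogonal to $F_j$, which contains $c_{F_0},\dots,c_{F_j}$. This proves~(a).

In (b) it suffices to consider one orthoscheme. Set
\[
u_j(x)=\frac{\langle x-v_0,v_j-v_{j-1}\rangle}{|v_j-v_{j-1}|^2}\quad\text{for }j=1,\dots,k,\qquad u_0=1,\qquad u_{k+1}=0.
\]
The barycentric coordinates are $\lambda_j=u_j-u_{j+1}$, and hence
\begin{equation}\label{eq:angles}
\langle\nabla\lambda_i,\nabla\lambda_j\rangle\le0\ \text{ for }i\ne j,\qquad\text{with equality for }|i-j|\ge2.
\end{equation}
Thus projecting an interior point onto $\{\lambda_i=0\}$ does not decrease any $\lambda_j$ with $j\neq i$. The image lies in the relative interior of the facet. Facets of orthoschemes are orthoschemes, so the claim follows by induction.
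\end{proof}

\subsection{Uniform bisection}\label{sec:bisec}
Let $\Sigma_m=\{(y_0,\dots,y_m)\colon y_i\ge0,\ \sum y_i=1\}$. We identify $\Sigma_m$ affinely with a Kuhn simplex and apply $mn$ uniform bisections. We call the result the triangulation of \emph{level} $n$. It is part of a Tucker--Whitney triangulation, which consists of reflected Kuhn cubes of side length $2^{-n}$, see~\cite[Sec.~2.1 and~4.1]{DST23}. Hence there is a finite set $\mathcal S_m$ of $m$-simplices such that every simplex of level $n$ has the form
\begin{equation}\label{eq:shapes}
y+2^{-n}\tau\qquad\text{with }y\in\Sigma_m\text{ and }\tau\in\mathcal S_m.
\end{equation}
Affine maps carry these triangulations to any other $m$-simplex.

\subsection{Infinitesimal scales}\label{sec:scales}
We fix a non-principal ultrafilter on $\N$, to which the words \emph{almost all} refer. Let $\K\supset\R$ be the ordered field of real sequences modulo equality of almost all terms. We use two standard facts, see~\cite[Thm.~4.1.9 and~6.1.1]{CK90}.
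\begin{itemize}
\item \emph{Transfer.} A first-order statement in the language of ordered fields holds for given elements of $\K$ if and only if it holds in $\R$ for almost all of their terms.
\item \emph{Saturation.} A decreasing sequence of non-empty subsets of $\K^k$, each defined by a first-order formula with parameters in $\K$, has a common point.
\end{itemize}
Polytopes over $\K$ have finitely many vertices, and dissections have finitely many pieces, in the ordinary sense of the word finite. By transfer, elementary polytope geometry and Lemma~\ref{lem:center} hold over $\K$. From now on all objects are defined over $\K$ unless they are called real.

An element $a\in\K$ is \emph{limited} if $|a|\le n$ for some $n\in\N$, and \emph{infinitesimal} if $|a|\le1/n$ for all $n\in\N$. A limited element differs by an infinitesimal from a unique real number, its standard part $\st a$. These notions apply to vectors componentwise. For non-negative functions $u,v$ on a set we write
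\begin{align*}
u\lesssim v&\quad\text{if }u\le Cv\text{ for a real constant }C,\\
u\ll v&\quad\text{if }u\le \eps v\text{ for an infinitesimal constant }\eps,
\end{align*}
and $u\eqsim v$ if $u\lesssim v\lesssim u$. A \emph{Lipschitz} function is an affine function with limited gradient. A \emph{limited combination} is a linear combination with limited coefficients. A simplex is \emph{fat} if its edges are limited and its volume is not infinitesimal.

\begin{definition}[Center with margin]
Let $g\ge0$ be a function on a polytope $P$. A center $c$ of $P$ is a \emph{$g$-center} if
\[
\dist(c_F,\aff H)\gtrsim g(c_F)\qquad\text{for all faces $F$ and all facets }H\not\supset F.
\]
\end{definition}

\begin{lemma}[Stability]\label{lem:stable}
Let a real simple $k$-polytope in $\R^k$ with center $c$ be given by one inequality for each facet. If the coefficients are changed by infinitesimals, then the new inequalities define a polytope with the same face lattice and with $1$-center~$c$.
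\end{lemma}

\begin{proof}
A small real perturbation preserves the face lattice of a simple polytope. Each $\aff F$ is given by independent equations, so $c_F$ depends continuously on the coefficients. Hence there is a real $r>0$ such that, under all perturbations of size at most $r$, the point $c$ remains a center and all distances in question are at least $r$. Now apply transfer.
\end{proof}

We prove the following two statements by a joint induction on the dimension. Boxes and their size functions are defined in the next section.
\begin{itemize}
\item[$(H_d)$] Every real $d$-polytope has a dissection into real orthoschemes.
\item[$(B_d)$] Every box in $\K^d$ with size function $\rho$ has a dissection into polytopes with $\rho$-centers.
\end{itemize}
The uniform bound will follow from $(B_d)$. The margin is what allows us to use this statement in higher dimensions.

\section{Cells and boxes}\label{sec:cells}

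This section introduces a class of polytopes that resemble products of simplices with varying sizes. Section~\ref{sec:subdiv} shows that the class is closed under the subdivisions we need.

\subsection{Walls and widths}
Consider finitely many Lipschitz functions on $\K^d$, called \emph{walls}, which are partitioned into \emph{groups}. A group $(f_0,\dots,f_m)$ has \emph{order} $m\ge1$ and \emph{width} $h=f_0+\dots+f_m$. We assume that the orders add up to $d$. A \emph{parameter} assigns to each group a point $y\in\Sigma_m$ and with it the equations
\begin{equation}\label{eq:system}
f_i-y_ih=0\qquad\text{for }i=1,\dots,m.
\end{equation}
The equation for $i=0$ follows from these. All groups together give a linear system of $d$ equations on $\K^d$.

\begin{definition}[Cell and box]
The set $P$ on which all walls are non-negative is a \emph{cell} if for every parameter
\begin{itemize}
\item[(C1)] the determinant of the system is not infinitesimal, and
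\item[(C2)] the solution of the system lies in $P$.
\end{itemize}
A group of order one is a \emph{pair}. A \emph{box} is a cell whose groups are $d$ pairs $(f_i^-,f_i^+)$. If $h_1,\dots,h_d$ are their widths, then $\rho=\min_ih_i$ is the \emph{size function} of the box.
\end{definition}

The walls are part of the data of a cell, and widths may vanish on its boundary. We record three observations.

First, every point at which all walls are non-negative solves the system for some parameter. Indeed, take $y_i=f_i/h$ if $h>0$, and any $y$ if $h=0$. By Cramer's rule a cell is therefore bounded, and thus a polytope.

Second, the modulus of the determinant attains its minimum over all parameters, by transfer. So it has a positive real lower bound.

Third, consider a pair $(f^-,f^+)$, whose equation reads $f^-=\theta h$ with $\theta\in[0,1]$. Fixing the parameters of all other groups determines a line. By (C2) this line contains a point of $P$ with $f^-=0$ and a point of $P$ with $f^+=0$. We call the segment between them a \emph{chord} of the pair.

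The next lemma is a piecewise linear case of the decompositions into cells with bounded slopes due to Kurdyka~\cite{Kur92} and Parusi\'nski~\cite{Par94}.

\begin{lemma}[Dissection into boxes]\label{lem:boxes}
Every $d$-polytope $P\subset\K^d$ has a dissection into boxes.
\end{lemma}

\begin{proof}
For $d=1$ this is clear. For $d\geq 2$ choose a real unit vector $e$ that is not orthogonal to the standard part of any unit facet normal of $P$. In coordinates $(w,z)\in e^\perp\times\K$ all facets lie in graphs of Lipschitz functions of $w$. Hence $P$ has a dissection into sets $\{w\in Q,\ a(w)\le z\le b(w)\}$ with polytopes $Q$ and Lipschitz functions $a\le b$ on $Q$. By induction we may assume that $Q$ is a box. Adding the pair $(z-a,b-z)$ to its walls does not change the modulus of the determinant, and (C2) holds since $a\le b$ on $Q$.
\end{proof}

\subsection{Subdivision of cells}\label{sec:subdiv}

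\begin{lemma}[Subdividing a group]\label{lem:group}
Let $f=(f_0,\dots,f_m)$ be a group of width $h$ in a cell $P$. Let $0<\delta\le1$ and let $\tau\subset\Sigma_m$ be an $m$-simplex such that $\delta^{-1}\tau$ is fat. Then $P\cap\{f\in h\tau\}$ is a cell in which $f$ is replaced by a group of width $\delta h$. The new walls are limited combinations of $f_0,\dots,f_m$.
\end{lemma}

\begin{proof}
Extend the barycentric coordinates of $\tau$ to linear forms $\beta_0,\dots,\beta_m$ on $\K^{m+1}$. The forms $\delta\beta_l$ have limited coefficients. We take $\delta\beta_l(f)$ as new walls. Their sum is $\delta h$, and they are non-negative exactly if $f$ lies in the cone over $\tau$. For $y\in\tau$ the equations belonging to the new parameter $\beta(y)$ read $\delta\beta_l(f-hy)=0$. By fatness, $\delta\beta$ restricts to an automorphism of $\{\sum y_i=0\}$ that is limited and has a limited inverse. Thus (C1) and (C2) are inherited from $P$.
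\end{proof}

If $\tau$ runs through a dissection of $\Sigma_m$, then these cells form a dissection of $P$.

\begin{lemma}[Splitting a pair]\label{lem:split}
Let $(f^-,f^+)$ be a pair of width $h$ in a cell $P$, and let $\varphi$ be Lipschitz with $0\le\varphi\le h$ on $P$. Replace the pair by
\[
(f^-,\varphi-f^-)\qquad\text{or by}\qquad(f^--\varphi,f^+).
\]
If the new walls satisfy {\rm(C1)}, then they define a cell. It equals $P\cap\{f^-\le\varphi\}$ in the first case and $P\cap\{f^-\ge\varphi\}$ in the second.
\end{lemma}

\begin{proof}
The new equation reads $f^-=\chi$ with $\chi=\theta\varphi$ or $\chi=\varphi+\theta(h-\varphi)$. Since $0\le\chi\le h$ on $P$, the function $f^--\chi$ has a zero on every chord. So the unique solution of the new system lies in $P$, and the new walls are non-negative there. Every point at which the new walls are non-negative is such a solution and hence belongs to $P$. This yields (C2) and the two identities.
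\end{proof}

Select some groups of a cell. A \emph{$\delta$-piece} is a cell obtained by applying Lemma~\ref{lem:group} to each selected group with a simplex $y+\delta\tau\subset\Sigma_m$, where $\tau\in\mathcal S_m$. By~\eqref{eq:shapes} the cell has a dissection into $2^{-n}$-pieces for each $n\in\N$.

\begin{lemma}[Infinitesimal refinement]\label{lem:refine}
For $N\in\N$ let $\mathcal P_N$ be a first-order property of $\delta$ and of the walls of a $\delta$-piece, possibly with parameters in $\K$, such that $\mathcal P_N$ implies $\mathcal P_{N+1}$. Suppose that every $\delta$-piece with infinitesimal $\delta>0$ satisfies some $\mathcal P_N$. Then there is an $n\in\N$ such that all $2^{-n}$-pieces satisfy $\mathcal P_n$.
\end{lemma}

\begin{proof}
Let $X_n$ be the set of data $(\delta,y,\tau)$ of the $\delta$-pieces with $0<\delta\le2^{-n}$ that violate $\mathcal P_n$. These sets decrease and have no common point. By saturation one of them is empty.
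\end{proof}

We apply the lemma to statements asserting that a certain dissection exists. Then $\mathcal P_N$ says that it exists with at most $N$ pieces of at most $N$ vertices each, and that all constants hidden in $\lesssim$, in the Lipschitz condition, and in (C1) are at most $N$. This is a first-order property.

\section{Ordering the widths}\label{sec:order}

The direction in which a box is thinnest may change from point to point. In this section we remove such changes while keeping the size function up to a real factor.

A box $B'\subset B$ is a \emph{subbox} of $B$ if each of its walls is bounded above on $B'$ by the corresponding wall of $B$. In particular, its widths satisfy $h_i'\le h_i$ on $B'$. This relation is transitive. The $\delta$-pieces of a box and the parts in Lemma~\ref{lem:split} are subboxes.

\begin{proposition}[Ordering two functions]\label{prop:order}
Let $B$ be a box with widths $h_i$. Let $g_1,g_2$ be Lipschitz and non-negative on $B$, and set $G=g_1+g_2$. Then $B$ has a dissection into subboxes $B'$ such that on each of them
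\begin{equation}\label{eq:order}
h_i'\gtrsim\min(h_i,G)\ \text{ for all }i,\qquad\text{and}\qquad g_l\gtrsim G\ \text{ for some }l\in\{1,2\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $I\subset\{1,\dots,d\}$ be a set of directions with
\begin{equation}\label{eq:used}
h_i\lesssim G\quad\text{on $B$ for all }i\in I.
\end{equation}
The empty set qualifies. We use downward induction on $\#I$, for all boxes and functions at once. For $\#I=d$ the proof ends in Step~2 and does not use the induction hypothesis.

\textit{Step 1 (Refinement).} By Lemma~\ref{lem:refine}, with all pairs selected, it suffices to prove the claim for $\delta$-pieces with infinitesimal $\delta$. Indeed, the $2^{-n}$-pieces are subboxes with widths $2^{-n}h_i\eqsim h_i$. Thus we may assume that all $\nabla h_i$ are infinitesimal and that $h_i\ll G$ for $i\in I$.

\textit{Step 2 (Normalization).} By (C1) the functions $\xi_i=f_i^-$ form a limited affine change of coordinates with limited inverse. Write $g_l=b_l+\sum_ia_{li}\xi_i$ with limited $a_{li}$, and set $\tilde g_l=g_l-\sum_{i\in I}a_{li}\xi_i$. Since $0\le\xi_i\le h_i$, there is an infinitesimal $\eps>0$ with $|\tilde g_l-g_l|\le\eps G$ on $B$. The functions
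\[
\hat g_l=\tilde g_l+2\eps(\tilde g_1+\tilde g_2)
\]
are non-negative on $B$ and satisfy $|\hat g_l-g_l|\ll G$. Hence \eqref{eq:order} for $\hat g_1,\hat g_2$ implies \eqref{eq:order} for $g_1,g_2$. So we may assume that $a_{li}=0$ for $i\in I$.

If all $a_{li}$ vanish, then $g_1$ and $g_2$ are constant and we take $B'=B$. Otherwise we divide both functions by $\max|a_{li}|$. As this number is limited, \eqref{eq:used} is preserved and the claim only becomes stronger. After renumbering we have $|a_{1i}|=1$ for some $i\notin I$.

\textit{Step 3 (Growth along chords).} Suppose that $a_{1i}=1$ and let $x\in B$. Choose a parameter $\theta$ belonging to $x$, and let $x'\in B$ be the solution obtained by replacing $\theta_i$ with $0$. For $j\ne i$ we have
\[
|\xi_j(x)-\xi_j(x')|=\theta_j|h_j(x)-h_j(x')|\ll|x-x'|.
\]
Consequently $|x-x'|\lesssim\xi_i(x)$ and $g_1(x)-g_1(x')\ge\xi_i(x)/2$. Since $g_1(x')\ge0$, we obtain
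\begin{equation}\label{eq:growth}
g_1\ge f_i^-/2\qquad\text{on }B.
\end{equation}
If $a_{1i}=-1$, the other end of the chord gives $g_1\ge f_i^+/2$ in the same way, because $\nabla f_i^++\nabla\xi_i=\nabla h_i$ is infinitesimal. In that case we exchange the names of $f_i^-$ and~$f_i^+$.

\textit{Step 4 (Increasing $I$).} The functions $G$ and $h_i$ have a sum that satisfies \eqref{eq:used} for $I\cup\{i\}$. The induction hypothesis applied to them yields subboxes $B'$ with
\[
h_j'\gtrsim\min(h_j,G+h_i)\quad\text{for all }j,\qquad\text{in particular }h_i'\eqsim h_i.
\]
On each $B'$ one of the following cases occurs.

\textit{Case 1 ($h_i\lesssim G$).} Then \eqref{eq:used} holds on $B'$ for $I\cup\{i\}$, and the induction hypothesis applies to $g_1,g_2$ on $B'$.

\textit{Case 2 ($G\lesssim h_i$).} We split the $i$-th pair of $B'$ at $\varphi=\kappa G$. The real number $\kappa>0$ is chosen so small that $\kappa G\le h_i'/2$ on $B'$ and that (C1) persists for both parts. By Lemma~\ref{lem:split} both parts are subboxes. The second one has $i$-th width at least $h_i'/2$. On it we have $f_i^-\ge\kappa G$, so \eqref{eq:growth} gives $g_1\gtrsim G$. The first part has $i$-th width $\kappa G$. It satisfies \eqref{eq:used} for $I\cup\{i\}$, and the induction hypothesis applies to $g_1,g_2$ on it.

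Each of these operations preserves the lower bound $\min(h_j,G)$ on the $j$-th width up to a real factor. This proves \eqref{eq:order}.
\end{proof}

\begin{corollary}[Thinnest direction]\label{cor:thinnest}
A box with size function $\rho$ has a dissection into boxes whose widths satisfy, after renumbering, $\rho\lesssim h_1'\lesssim h_j'$ for all $j$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:order} successively to all pairs $h_a,h_b$ of original widths. Since $h_a+h_b\ge\rho$, the widths of the resulting subboxes satisfy $\rho\lesssim h_j'\le h_j$. On each subbox the original widths are totally ordered by $\lesssim$. If $h_1$ is a smallest one, then $h_1'\le h_1\lesssim\rho\lesssim h_j'$.
\end{proof}

\section{Tubes and layers}\label{sec:tubes}

Refining the thinnest direction of a box produces a tube. Section~\ref{sec:layers} removes layers along its walls, and Section~\ref{sec:core} dissects the remaining core.

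\begin{definition}[Tube]
A \emph{tube of order} $m\in\{1,\dots,d\}$ is a cell $P\subset\K^d$ with one group $\eta=(\eta_0,\dots,\eta_m)$ of width $h$ and $d-m$ further pairs of widths $h_j$, such that
\[
\nabla h\text{ is infinitesimal}\qquad\text{and}\qquad h\ll h_j\ \text{ on $P$ for all }j.
\]
We call $\eta_0,\dots,\eta_m$ the \emph{fiber walls} and $h$ the \emph{thickness} of the tube.
\end{definition}

The real vectors $\nu_i=\st\nabla\eta_i$ add up to zero. By (C1) they span a space $V\subset\R^d$ of dimension $m$. The \emph{profile} of the tube is the real $m$-simplex in $V$ with barycentric coordinates $\frac1{m+1}+\langle\nu_i,\cdot\rangle$. Its barycenter is the origin.

\begin{lemma}[Profiles]\label{lem:profile}
Assume $(H_m)$. Every tube of order $m$ has a dissection into tubes whose profiles are orthoschemes. They have the same order, thickness, and pairs as the given tube. Their fiber walls arise from the old ones by real invertible linear maps.
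\end{lemma}

\begin{proof}
Dissect the profile into orthoschemes. In barycentric coordinates this is a dissection of $\Sigma_m$ into real simplices, to which we apply Lemma~\ref{lem:group} with $\delta=1$. The new profiles are translates of the orthoschemes.
\end{proof}

\subsection{Layers}\label{sec:layers}

\begin{lemma}[Removing a layer]\label{lem:layer}
Let $P$ be a tube of order $m<d$ with thickness $h$, and let $f$ be a wall in one of its $d-m$ pairs. Let $\psi=\sum c_i\eta_i$ with limited $c_i\ge1$.
\begin{enumerate}
\item The set $P\cap\{f\ge\psi\}$ is a tube, with $f$ replaced by $f-\psi$.
\item The \emph{layer} $P\cap\{f\le\psi\}$ is a cell, with the pair of $f$ replaced by $(f,\psi-f)$.
\item The layer has a dissection into tubes of order $m+1$ with thickness $h$, in which the other pairs are unchanged. Their fiber walls are limited combinations of $\eta_0,\dots,\eta_m,f$, and vice versa.
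\end{enumerate}
\end{lemma}

\begin{proof}
On $P$ we have $\psi\eqsim h\ll h_j$. For every $y\in\Sigma_m$ we can write
\[
\psi=\sum_ic_i(\eta_i-y_ih)+\Bigl(\sum_ic_iy_i\Bigr)h .
\]
The first sum is a combination of the fiber equations, and the second term has an infinitesimal gradient. Adding a limited multiple of $\psi$ to the equation of a pair therefore changes the determinant only by an infinitesimal. Hence (C1) holds for both parts, and Lemma~\ref{lem:split} gives (a) and (b).

For (c) we use the staircase triangulation of the prism
\[
\Bigl\{(y,r)\colon y\in\Sigma_m,\ 0\le r\le\sum c_iy_i\Bigr\}.
\]
With the vertices $e_i$ of $\Sigma_m$, its simplices are $[(e_0,0),\dots,(e_i,0),(e_i,c_i),\dots,(e_m,c_m)]$ for $i=0,\dots,m$. They are fat. For each of them we extend the barycentric coordinates to linear forms on $\K^{m+2}$ and evaluate these at $(\eta,f)$. This gives $m+2$ walls with sum $h$, which replace the groups $\eta$ and $(f,\psi-f)$. As in Lemma~\ref{lem:group}, their equations are equivalent to $\eta=hy$ and $f=rh$. These in turn are equivalent to the equations $\eta=hy$ and $f=\theta\psi$ of the layer, where $r=\theta\sum c_iy_i$. Both transformations are limited with limited inverse. So (C1) and (C2) follow from~(b).
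\end{proof}

We choose the layers such that the new walls are exactly orthogonal to the \emph{axis}
\[
W=\{\eta_0=\dots=\eta_m\}.
\]
This is an affine space of dimension $d-m$. Let $\pi$ be the orthogonal projection onto $W$, and let $W^\perp$ be the span of the vectors $\nabla\eta_i-\nabla\eta_0$ for $i=1,\dots,m$. The standard parts of these vectors form a basis of $V$. Hence the standard part of an orthonormal basis of $W^\perp$ is an orthonormal basis of $V$, and there are limited vectors $q_i$ with $x-\pi x=\sum_i\eta_i(x)q_i$ for all $x$. For each wall $f$ of the $d-m$ pairs we set
\begin{equation}\label{eq:psi}
\hat f=(f-L_fh)\circ\pi\qquad\text{and}\qquad\psi_f=f-\hat f.
\end{equation}
Then
\[
\psi_f=\sum_i\bigl(\langle\nabla f,q_i\rangle+L_f(1-\langle\nabla h,q_i\rangle)\bigr)\eta_i .
\]
Here $L_f$ is any limited number so large that all coefficients are at least one. We apply Lemma~\ref{lem:layer} with $\psi_f$ to these walls one after another, in any order. What remains is the \emph{core}
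\[
R=\{\eta_i\ge0\text{ for all }i,\ \hat f\ge0\text{ for all }f\},
\]
which is again a tube.

\subsection{The core}\label{sec:core}

\begin{lemma}[Core]\label{lem:core}
Assume $(B_{d-m})$ and suppose that the profile is an orthoscheme. Then the core has a dissection into polytopes with $h$-centers.
\end{lemma}

\begin{proof}
We may assume that $R$ has dimension $d$.

\textit{Step 1 (Base and fiber).} Let $Q=\{w\in W\colon\hat f(w)\ge0\text{ for all }f\}$. The fiber equations for the barycenter of $\Sigma_m$ define $W$. For such parameters the system of $R$ is block triangular with respect to $W$ and $W^\perp$, with limited blocks. Thus (C1) and (C2) for $R$ show that $Q$ is a box in $W$ and that $Q\subset R$. In particular, the size function $\rho$ of $Q$ satisfies $0\le h\lesssim\rho$ on $Q$.

For $w\in W$ and $z\in W^\perp$ we have $\eta_i(w+z)=\frac{h(w)}{m+1}+\langle\nabla\eta_i,z\rangle$. Set
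\[
Z=\Bigl\{z\in W^\perp\colon\tfrac1{m+1}+\langle\nabla\eta_i,z\rangle\ge0\text{ for all }i\Bigr\}.
\]
In orthonormal coordinates the standard parts of these inequalities define the profile. By Lemmas~\ref{lem:center} and~\ref{lem:stable}, $Z$ is a simplex with limited vertices and with $1$-center $0$. Moreover,
\[
R=\{w+z\colon w\in Q,\ z\in h(w)Z\}.
\]
By $(B_{d-m})$ the box $Q$ has a dissection into polytopes $\sigma$ with $h$-centers $c$. It remains to show that $c$ is an $h$-center of
\[
R_\sigma=\{w+z\colon w\in\sigma,\ z\in h(w)Z\}.
\]

\textit{Step 2 (Faces).} The polytope $R_\sigma$ is defined by the facet inequalities of $\sigma$ and by $\eta_i\ge0$. Sorting its points by their active inequalities, we find two kinds of faces. The first kind are the faces $F$ of $\sigma$ on which $h$ vanishes. For these $c_F\in\relint F$ and $h(c_F)=0$, so nothing more is required. The second kind are the sets
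\[
E=\{w+z\colon w\in F,\ z\in h(w)G\},
\]
where $G$ is a face of $Z$ and $F$ is a face of $\sigma$ on which $h$ does not vanish identically. In this case $h(c_F)>0$.

\textit{Step 3 (Projections).} Let $p$ be the projection of $0$ onto $\aff G$. The affine hull of $E$ consists of the points $w+h(w)p+z'$ with $w\in\aff F$ and $z'$ parallel to $G$. Therefore $c_E=w+h(w)p$, where $w\in\aff F$ minimizes $|w-c|^2+h(w)^2|p|^2$. With the gradient $\nabla_Fh$ of $h$ along $F$ this gives
\[
w-c_F=-h(w)|p|^2\nabla_Fh\qquad\text{and}\qquad h(w)=\frac{h(c_F)}{1+|p|^2|\nabla_Fh|^2}.
\]
Since $p$ is limited and $\nabla h$ is infinitesimal, we obtain
\[
|w-c_F|\ll h(c_F)\qquad\text{and}\qquad h(c_E)\eqsim h(w)\eqsim h(c_F)>0.
\]
Normalize the facet inequalities of $\sigma$ to have unit gradients. Those not active on $F$ have values $\gtrsim h(c_F)$ at $c_F$, and hence also at $w$. For the fiber walls not active on $G$, the margin of $Z$ yields
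\[
\eta_i(c_E)=h(w)\Bigl(\tfrac1{m+1}+\langle\nabla\eta_i,p\rangle\Bigr)\gtrsim h(w).
\]
So every inequality of $R_\sigma$ that is not active on $E$ has a value $\gtrsim h(c_E)>0$ at $c_E$. All gradients are limited. Thus $c_E\in\relint E$ with the required margin.
\end{proof}

Lemmas~\ref{lem:profile}, \ref{lem:layer}, and~\ref{lem:core} combine to give the main result of this section.

\begin{proposition}[Increasing the order]\label{prop:peel}
Assume $(H_k)$ and $(B_k)$ for all $k<d$. Every tube in $\K^d$ of order $m<d$ and thickness $h$ has a dissection into polytopes with $h$-centers and tubes of order $m+1$ and thickness $h$.
\end{proposition}

\section{Simplices of fixed shape}\label{sec:real}

Iterating Proposition~\ref{prop:peel} leads to tubes of order $d$, and for those we need $(H_d)$. In this section we derive it from the lower dimensional statements. We cut a real simplex into tubes that taper to thickness zero at one end and have an almost orthogonal wall at the other. For such tubes the last step of the iteration can be avoided.

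The number of pieces does not matter here. A polytope over $\K$ is represented by a sequence of real polytopes. We call it \emph{weakly dissectable} if almost all terms have a dissection into orthoschemes. By transfer, polytopes with a center are weakly dissectable, and so are polytopes with a dissection into weakly dissectable pieces.

Throughout this section $\eps\in\K$ is the infinitesimal represented by $(2^{-n})_{n\in\N}$. We use the following \emph{selection principle}. Suppose that the $n$-th term of $P$ is dissected into polytopes with a bounded number of vertices, where the number of pieces may grow with $n$. If every choice of one piece for each $n$ represents a weakly dissectable polytope, then $P$ is weakly dissectable. Indeed, otherwise we could choose for almost all $n$ a piece that has no dissection into orthoschemes.

\begin{proposition}[Real polytopes]\label{prop:real}
If $(H_k)$ and $(B_k)$ hold for all $k<d$, then $(H_d)$ holds.
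\end{proposition}

\begin{proof}
The cases $d\le2$ are elementary, so let $d\ge3$. It suffices to show that a real $d$-simplex, viewed as a constant sequence, is weakly dissectable. We write it as the join of opposite faces $A$ and $B$ of dimensions $p,q\ge1$ with $p+q=d-1$. Let $s$ be the real affine function with $s=0$ on $A$ and $s=1$ on $B$.

\textit{Step 1 (Bisection of two subsimplices).} The joins of the simplices of level $n$ in $A$ with those of level $n$ in $B$ triangulate the simplex. By \eqref{eq:shapes} and the selection principle it suffices to treat
\[
S=\conv(a\cup b),
\]
where $a\subset A$ is a $p$-simplex, $b\subset B$ is a $q$-simplex, and $\eps^{-1}a$ and $\eps^{-1}b$ are fat. Choose vertices $u$ of $a$ and $v$ of $b$, and set
\[
e=v-u\qquad\text{and}\qquad t(x)=\langle x-u,e\rangle/|e|^2.
\]
On $S$ we have $|t-s|\lesssim\eps$. We cut $S$ at $t=1/2$. By symmetry it suffices to treat the half with $t\le1/2$.

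\textit{Step 2 (Cells).} Let $\alpha_0,\dots,\alpha_p$ and $\beta_0,\dots,\beta_q$ be the barycentric coordinates of $S$ belonging to the vertices of $a$ and $b$. Then $\sum\beta_i=s$. We divide the half according to which $\alpha_j$ is largest, and consider the part where this is $\alpha_0$. It is defined by
\begin{itemize}
\item the group $(\eps\beta_0,\dots,\eps\beta_q)$ of width $\eps s$,
\item the \emph{lateral} pairs $(\eps\alpha_j,\eps\alpha_0-\eps\alpha_j)$ for $j=1,\dots,p$, of width $\eps\alpha_0\eqsim\eps$,
\item the \emph{axial} pair $(s,\omega)$ with $\omega=1/2-t$, of width $\eqsim1$.
\end{itemize}
We check that this is a cell. The edges of $a$ at $u$ and of $b$ at $v$, divided by $\eps$, form together with $e$ a limited basis whose determinant is not infinitesimal. All walls have limited derivatives along this basis. The non-axial walls have infinitesimal derivatives along $e$. The $\alpha_j$ are constant along $b$ and the $\beta_i$ are constant along $a$. Hence, up to infinitesimals, the system is block triangular in this basis. Its diagonal blocks have determinants $\pm(1+\theta_1+\dots+\theta_p)$, $\pm1$, and $\pm1$, where $\theta_j$ are the lateral parameters. This proves (C1).

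The non-axial equations describe the line through a point of $b$ and the point of $a$ with coordinates proportional to $(1,\theta_1,\dots,\theta_p)$. The axial equation has a solution on this line between $s=0$ and $t=1/2$. This proves (C2).

We subdivide the first group once more at level $n$ and use Lemma~\ref{lem:group} and the selection principle. It then remains to treat a tube of thickness $h=\eps^2s$.

\textit{Step 3 (Removing layers).} Call a tube in $S$ \emph{slender} if it has thickness $h=\eps^2s$, if $(s,\omega)$ is one of its pairs, and if the following holds.
\begin{enumerate}[label=(\roman*)]
\item All walls other than $s$ and $\omega$ have infinitesimal derivatives along $e$.
\item The widths of the remaining, lateral, pairs are $\eqsim\eps$ on the tube. Any two of them differ by a limited combination of the fiber walls.
\end{enumerate}
The tube from Step~2 is slender. We show that all slender tubes are weakly dissectable, by downward induction on their order $m\le d-1$.

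By Lemma~\ref{lem:profile} we may assume that the profile is an orthoscheme. On the axis $W$ all fiber walls equal $h/(m+1)$. By (ii) the lateral widths differ on $W$ by limited multiples of $h$. After enlarging some of the numbers $L_f$ in \eqref{eq:psi}, all new lateral pairs $(\hat f_j^-,\hat f_j^+)$ therefore have the same width $h'$ on $W$. As they depend only on $\pi x$, this holds everywhere.

We first remove the layers at the lateral walls; for $m=d-1$ there are none. By Lemma~\ref{lem:layer} they have dissections into slender tubes of order $m+1$, and the induction hypothesis applies. The layer at $s$ has lower dimension, because $s\le\psi_s\lesssim\eps^2s$ forces $s=0$. We remove the layer $E$ at $\omega$ last. The core is covered by Lemma~\ref{lem:core}, so only $E$ remains.

\textit{Step 4 (The last layer).} The walls of $E$ are the fiber walls $\eta$, the pair $(\omega,\psi_\omega-\omega)$, and $k=d-1-m$ lateral pairs of common width $h'\eqsim\eps$.

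If $k\ge1$, the point $(\hat f_1^-,\dots,\hat f_k^-)/h'$ ranges over $[0,1]^k$. By the selection principle, applied to the grids of mesh size $2^{-n}$, we may restrict it to a cube $\theta+\eps[0,1]^k$. Set $\zeta_j=\hat f_j^--\theta_jh'$. By (C1) the vectors $\st\nabla\zeta_j$ form a basis of a real space $U$. Using $(H_k)$ we dissect the parallelotope
\[
\{z\in U\colon0\le\langle\st\nabla\zeta_j,z\rangle\le1\text{ for all }j\}
\]
into orthoschemes. This corresponds to a dissection of $[0,1]^k$ into real simplices $\tau$, and we cut accordingly into the pieces $\{\zeta\in\eps h'\tau\}$. In such a piece the lateral pairs are replaced by one group $\gamma$ of width $\eps h'$. It consists of the barycentric coordinates of $\tau$, evaluated at $\zeta/(\eps h')$ and multiplied by $\eps h'$. If $k=0$, we omit $\gamma$ and $U$.

Each piece is now defined by the groups $\eta$, $\gamma$, and $(\omega,\psi_\omega-\omega)$. Since $s\eqsim1$ on $E$, their widths $h$, $\eps h'$, and $\psi_\omega$ are all $\eqsim\eps^2$ there. The spaces $V$, $U$, and $\R\st e$ are mutually orthogonal. Indeed, $U\perp V$ because the $\zeta_j$ depend only on $\pi x$, and both spaces are orthogonal to $\st e$ by~(i). In particular, the component of $\nabla\omega$ in $W^\perp$ is infinitesimal. So $\psi_\omega=\omega-\omega\circ\pi+L_\omega\, h\circ\pi$ has an infinitesimal gradient, as do $h$ and $\eps h'$.

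Fix a point $x_0$ of the piece, substitute $x=x_0+\eps^2z$, and divide all walls by $\eps^2$. The resulting functions of $z$ have limited coefficients. In each group their standard parts add up to a positive constant. They define an orthoscheme in $V$, an orthoscheme in $U$, and an interval in $\R\st e$, respectively. The orthogonal product of these is a simple $d$-polytope. By Lemmas~\ref{lem:center} and~\ref{lem:stable} the piece has a center, which completes the proof.
\end{proof}

\section{Summary: Proof of Theorems~\ref{thm:main} and~\ref{thm:cons}}\label{sec:summary}

We first close the induction and then return to real simplices.

\begin{proposition}[Joint induction]\label{prop:induction}
The statements $(H_d)$ and $(B_d)$ hold for all $d\ge1$.
\end{proposition}

\begin{proof}
Assume both statements in all dimensions $1\le k<d$. Proposition~\ref{prop:real} gives $(H_d)$.

\textit{Step 1 (Tubes).} We claim that every tube of thickness $h$ has a dissection into polytopes with $h$-centers. After at most $d-1$ rounds of Proposition~\ref{prop:peel} only tubes of order $d$ are left. By $(H_d)$ and Lemma~\ref{lem:profile} we may assume that their profiles are orthoschemes. Let $x_0$ be an interior point of such a tube, so that $h(x_0)>0$. Substitute $x=x_0+h(x_0)z$ and divide the walls by $h(x_0)$. Their standard parts define a translate of the profile. By Lemmas~\ref{lem:center} and~\ref{lem:stable} the rescaled tube has limited vertices and a $1$-center. Hence $h\lesssim h(x_0)$ on the tube, and it has an $h$-center.

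\textit{Step 2 (Boxes).} Consider a box with size function $\rho$. By Corollary~\ref{cor:thinnest} we may pass to boxes with $\rho\lesssim h_1\lesssim h_j$ for all $j$. Select the first pair of such a box. For infinitesimal $\delta$ every $\delta$-piece is a tube of order one and thickness $\delta h_1$. By Step~1 it has a dissection into polytopes with $\delta h_1$-centers. By Lemma~\ref{lem:refine} the same holds for $\delta=2^{-n}$ with some $n\in\N$. Since $2^{-n}h_1\gtrsim\rho$, this proves $(B_d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that for each $n\in\N$ there is a real $d$-simplex $T_n$ with no dissection into at most $n$ orthoschemes. The sequence $(T_n)$ represents a $d$-simplex $T\subset\K^d$. By Lemma~\ref{lem:boxes} it has a dissection into boxes, by $(B_d)$ into polytopes with centers, and by Lemma~\ref{lem:center} into orthoschemes. Let $N\in\N$ be their number. Having a dissection into $N$ orthoschemes is a first-order property of the vertices of $T$. By transfer almost all $T_n$ have this property, among them one with $n\ge N$. This is a contradiction.
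\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
A pulling triangulation of the boundary of a $d$-polytope with $n$ vertices is isomorphic to the boundary complex of a simplicial $d$-polytope with $n$ vertices. By the upper bound theorem~\cite{McM70} it has $O(n^{\lfloor d/2\rfloor})$ facets. We cone them from an interior point and apply Theorem~\ref{thm:main}. Conversely, in a dissection every facet of the polytope contains a facet of some orthoscheme, and an orthoscheme has only $d+1$ facets. The number of facets of a cyclic polytope is of order $n^{\lfloor d/2\rfloor}$. This proves~(a).

A spherical $d$-simplex is the spherical vertex figure of a Euclidean $(d+1)$-simplex at a vertex $v$. Dissect this simplex into at most $N(d+1)$ orthoschemes. Those containing $v$ have $v$ as a vertex, and their vertex figures dissect the spherical simplex. By \eqref{eq:angles}, non-consecutive facets of an orthoscheme are perpendicular. This remains true when the facet opposite to $v$ is omitted from the list, which proves~(b).
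\end{proof}

\begin{remark}[Computability]
For given $d$ and $N$, the assertion that every $d$-simplex has a dissection into at most $N$ orthoschemes is a first-order sentence about $\R$. It is decidable by Tarski's theorem. Theorem~\ref{thm:main} therefore shows that the least admissible $N(d)$ is a computable function of $d$.
\end{remark}

\end{document}
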